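\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\def\K{\mathcal K}\def\L{\mathcal L}\def\J{\mathcal J}\def\O{\mathcal O}
\def\G{\mathcal G}\def\P{\mathcal P}\def\N{\mathcal N}\def\R{\mathcal R}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\CC{\mathbb C}\def\PP{\mathbb P}
\def\A{\mathsf A}\def\S{\mathsf S}\def\t{\mathbf t}\def\m{\mathfrak m}
\def\eq{\mathrm e_q}\def\p{\partial}\def\u{\underline}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\ft}{ft}
\DeclareMathOperator{\Eu}{Eu}\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\rk}{rk}

\title{Quantum K-Theory of Blowups, Flips and Projective Bundles}
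\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14N35}

\begin{document}

\begin{abstract}
We prove a wall-crossing theorem for genus-0 permutation-invariant quantum K-theory. It applies to the blowup of any projective manifold along any smooth centre, to the projectivization of any vector bundle, and to standard flips and flops arising from variation of GIT quotients. The $q$-difference modules of the two sides, supplemented by summands coming from the quantum K-theory of the centre with level structures, are the expansions at $0$ and $\infty$ of one module which is rational in the Novikov variable of the wall. The isomorphisms are defined over $\ZZ[q^{\pm1}]$. In particular, up to analytic continuation and a change of parameters, the quantum K-ring of a manifold is a direct factor of that of its blowup, and such flops preserve quantum K-rings.
\end{abstract}

\maketitle

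\section{Introduction}

The cohomology and the K-theory of a blowup are both assembled from those of the ambient manifold and of the centre. The quantum version of the first statement is a theorem of H.~Iritani \cite{I2}, which followed his work with Y.~Koto on projective bundles \cite{IK}. It has been extended to variations of GIT quotients by Z.~Gu, S.~Yu and T.Y.~Yu \cite{GYY}, and it underlies the birational invariants of \cite{KKPY}. For flops, see the earlier work of Y.-P.~Lee, H.-W.~Lin and C.-L.~Wang \cite{LLW}.

In quantum K-theory \cite{G,Lee}, most explicit results concern homogeneous spaces, GIT quotients of vector spaces, and complete intersections in them. A.~Givental and X.~Yan \cite{GY} display the main tools on grassmannians: fixed point localization, finite-difference operators, twisted invariants, level structures and Jackson sums. The closest result on birational transformations that we know is due to E.~Gonz\'alez and C.~Woodward \cite{GW}. They prove a wall-crossing formula for K-theoretic gauged potentials, and an invariance statement for symmetrized potentials under certain crepant wall-crossings. To our knowledge, no decomposition of the quantum K-theory of a general blowup or projective bundle has been available.

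In this paper we obtain such a decomposition with the tools of \cite{GY}. Write $M_Y$ for the $q$-difference module of a target $Y$, and $M_Y^E$ for its version with level structure $E$. Let $\widetilde X$ be the blowup of $X$ along a submanifold $Z$ with normal bundle $N$ of rank $r$, and let $s$ be the Novikov variable of an exceptional line. Our formula reads
\begin{equation}\label{intro}
M_{\widetilde X}\oplus M_Z\langle1\rangle\ \approx\ M_X\oplus M_Z^N\langle r\rangle .
\end{equation}
The sign $\approx$ means that the two sides, at suitable values of their parameters, are the expansions at $s=0$ and $s=\infty$ of a single module. The symbol $\langle r\rangle$ denotes a $q$-Mellin transform: the module is taken over Laurent series in an auxiliary variable $\Lambda$, and $s$ acts as $\Lambda^{\pm r}$ times a difference operator. This multiplies the rank by $r$. Everything is defined over $\ZZ[q^{\pm1}]$. We do not use the cohomological theorems. The quantum Hirzebruch--Riemann--Roch formula \cite{GT}, which links the two theories, has denominators and treats one root of unity at a time, and we do not see how to derive \eqref{intro} from them.

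In Section \ref{S2} we collect the properties of the big J-function that we need. In Section \ref{S3} we state the main theorem for a class of $\CC^\times$-manifolds $W$, and specialize it to blowups, projective bundles, flips and flops.

In Section \ref{S4} we localize the J-function of $W$ and construct shift operators. In Sections \ref{S5} and \ref{S6} we map the module of $W$ to the modules of its fixed components, and in Section \ref{S7} we prove that these maps add up to isomorphisms. This plan, with its master space, shift operators and Fourier transforms, is Iritani's \cite{I2}. Two of his ingredients need replacing. Quantum K-theory has no grading, so rationality in $s$ has to come from elsewhere; we derive it from a division argument in the equivariant parameter $\Lambda$. Also, we reach the centre by exact expansions at $\Lambda=0,\infty$ instead of stationary phase asymptotics. This is the reason why no denominators appear, and why level structures do.

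In Section \ref{S8} we put $q=1$ and decompose the quantum K-rings.

The shape of \eqref{intro} can be seen from the leading relation of Section \ref{S7}. For a blowup, at $q=1$ and modulo nilpotents, it is the equation of the curve
\[
(1-\Lambda^{-1})^r=s\,(1-\Lambda).
\]
The component $\Lambda=1$ carries the theory of $X$. The other component, $s=-\Lambda^{-1}(1-\Lambda^{-1})^{r-1}$, has $r$ branches. As $s\to\infty$, they all tend to $\Lambda=0$ and produce $M_Z^N\langle r\rangle$. As $s\to0$, only $r-1$ of them tend to $\Lambda=1$ and become part of the theory of $\widetilde X$. The last branch escapes to $\Lambda=\infty$ and produces the summand $M_Z\langle 1\rangle$, which has no analogue in cohomology. Such branches are familiar in physics as topological vacua of Chern--Simons-matter theories \cite{CK,IS}.

\section{The cone and the $q$-difference module}\label{S2}

For a smooth complex projective variety $Y$, let $K(Y)$ be its even topological K-group modulo torsion. Homology is also taken modulo torsion. A \emph{ground ring} is a $\lambda$-ring $R$, complete for a multiplicative filtration $R=R^{(0)}\supset R^{(1)}=R_+\supset\cdots$ with torsion-free quotients, such that $\Psi^kR^{(n)}\subset R^{(kn)}$. We call $y$ a \emph{line element} if $\Psi^ky=y^k$. The ring $R$ is equipped with Novikov monomials $Q^d\in R_+$ for the non-zero effective classes $d$. They are line elements, are multiplicative in $d$, and tend to $0$.

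The Euler class is normalized by $\Eu(L)=1-L^{-1}$. We put
\[
\Det V=(-1)^{\rk V}\det V,\qquad \eq(V)=\exp\sum_{k>0}\frac{\Psi^kV}{k(1-q^k)},\qquad (y;q)_k=\frac{\eq(q^ky)}{\eq(y)}\quad(k\in\ZZ),
\]
where $\Psi^kq=q^k$. Then
\begin{equation}\label{elem}
\eq(qV)=\Eu(V^\vee)\,\eq(V),\qquad 1/\Eu(V)=\Det(V)/\Eu(V^\vee).
\end{equation}
In particular $(y;q)_k=\prod_{m=0}^{k-1}(1-q^my)$ for $k\ge0$.

For an algebraic virtual bundle $V$ on $Y$, put $\u V=\ft_*\ev^*V-\ev_0^*V$ on the moduli space $Y_{0,n+1,d}$ of stable maps with markings $0,\dots,n$. Its rank is $c_1(V)\cdot d$. The \emph{big J-function of level $E$} is
\begin{equation}\label{J}
\J(\t)=1-q+\t(q)+\sum_{n,d}Q^d\,\ev_{0*}\Big[\frac{\O^{\rm vir}\otimes\Det\u E}{1-qL_0}\prod_{i=1}^n\t(L_i)\Big]^{S_n}.
\end{equation}
Here $E$ is an algebraic virtual bundle, and the input $\t$ is a Laurent polynomial with coefficients in $K(Y)\otimes R_+$. Permutations act on the coefficients from $R$ through Adams operations, as in \cite[Section 3]{GY}. The words ``Laurent polynomial'' and ``rational function'' are always understood modulo each $R^{(n)}$. The case $E=0$ is the untwisted theory. Up to signs, level $E=-lV$ is the level structure $(V,l)$ of Y.~Ruan and M.~Zhang \cite{RZ}.

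Let $\K$ be the space of Laurent polynomials over $K(Y)\otimes R$ divided by products of factors $1-q^k$. It is the direct sum of the space $\K_+$ of Laurent polynomials and the space $\K_-$ of functions regular at $0$ and vanishing at $\infty$. The sum in \eqref{J} lies in $\K_-$. No numerical denominators occur, since $S_n$-invariants are integer combinations of Schur functors of the coefficients of $\t$. The range of $\J$ is the \emph{cone} $\L=\L_Y^E\subset\K$.

Let $\epsilon^2=0$ and $\Psi^k\epsilon=0$ for $k>1$. We call $w$ \emph{tangent} to $\L$ at $f$ if $f+\epsilon w$ lies on the cone over $R[\epsilon]$. For $t\in K(Y)\otimes R_+$ and $\phi\in K(Y)$, define $U_t\phi$ by $\J(t+\epsilon\phi)=\J(t)+\epsilon U_t\phi$, and extend $U_t$ linearly to $\K$. This is Givental's operator $S_t^{-1}$. It is the identity modulo $R_+$, and $\J(t)=(1-q)U_t1$ by the string equation. The \emph{$q$-difference module} of $Y$ with parameter $t$ is
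\[
M_Y^E(t)=U_t\K_+ .
\]

\begin{Proposition}[Givental]\label{giv}
\begin{enumerate}
\item[(a)] Every $f\in\L$ has the form $(1-q)U_tv$, with $t\in K(Y)\otimes R_+$ and $v\in\K_+$, $v\equiv 1 \bmod R_+$. Tangent vectors at $f$ lie in $M_Y^E(t)$. Moreover $(1-q)\p_\phi U_t=U_t\circ(\phi\,\star_t)$, where $\star_t$ is the quantum K-product.
\item[(b)] Let $\deg$ be a $\ZZ$-grading of the rings $R/R^{(n)}$, compatible in $n$, for which $\Psi^k$ multiplies degrees by $k$. Let $P$ be a line bundle with $\deg Q^d=-c_1(P)\cdot d$. Then $\A=Pq^{\deg}$ preserves each $M_Y^E(t)$. If $y\in R_+$ is a line element of degree $0$ and $c\in\ZZ$, then $\eq(q^cy\A)^{\pm1}$ preserves $\L$.
\item[(c)] Let $V$ and $V'^\vee$ be algebraic virtual bundles multiplied by line elements of $R_+$. If $\L^{\rm tw}$ is defined by inserting the factor $1/\Eu(\u V^\vee)\Eu(\u{V'})$ into \eqref{J}, then $\eq(V)\,\eq(qV'^\vee)^{-1}\L^{\rm tw}=\L$.
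\end{enumerate}
\end{Proposition}

\begin{proof}
For $E=0$ and over $\QQ$, part (a) is proved in \cite{G7}, part (b) is \cite[Proposition and Theorem 1]{G8}, and part (c) is \cite[Corollary 3]{G11}. The assertion on tangent vectors follows by applying the rest of (a) over $R[\epsilon]$. We explain the three extensions made in the statement.

\emph{Gradings.} In \cite{G8} only Novikov variables have non-zero degree. In general, make the $Q^d$ independent variables, and record the positive and negative degrees of the homogeneous components of the input by two more variables. These can be regarded as the Novikov variables of two elliptic curves multiplied to $Y$, which carry no rational curves. Apply \cite{G8} to the product, restrict to $Y\times{\rm pt}$, and specialize the new variables.

\emph{Levels} (cf.\ \cite[Section 7]{GY}). Twist by the multiplicative class of $\u E$ which equals $(1-y'L)/(1-yL^{-1})$ on a line bundle $L$. Over $R[[y,y']]$, part (c) shows that the twisted cone differs from $\L_Y^0$ by a multiplication operator. This operator commutes with $q$ and with all the operators in (b) and (c), so (a)--(c) hold for the twisted cone. For inputs independent of $y,y'$, each assertion is, modulo $R^{(n)}$, an identity between rational functions with denominators $1-y^k$ and $1-y'^k$. It therefore survives the substitution $y'=1/y$, which turns the twisting class into $y^{-c_1(E)\cdot d}\Det\u E$. Now put $y=1$.

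\emph{Integrality.} The operator $U_t$ is invertible over $\ZZ$, so only the integrality of $t$ in (a) needs proof. Suppose $t=t'+t''$, with $t'$ integral and $t''$ of order $n$. Then $t''\equiv(U_{t'}^{-1}f)|_{q=1}$ modulo order $n+1$, and induction applies.
\end{proof}

We will use the rings $R((y))=\varprojlim(R/R^{(n)})((y))$, where $y$ is a line variable. Call an element \emph{small} if modulo $R_+$ it is a power series without constant term. For a superadditive function $\varphi\colon\ZZ_{\ge0}\to\ZZ_{\ge0}$, the closed span of the $y^kR^{(n)}$ with $k\ge-\varphi(n)$, filtered by $n+k+\varphi(n)$, is a ground ring. A small input and a system of Novikov monomials $Q^dy^{k(d)}$ always lie in such a subring. So the above theory applies over $R((y))$ by extension of scalars.

We also need points of the cone which are rational in $y$. Let $f\equiv1-q\bmod R_+$ be a Laurent polynomial in $q,y$ divided by a product of factors $1-q^k$, $1-y^k$ and $1-q^my$ ($k>0$, $m\in\ZZ$). Write $f=1-q+\t+f_-$, where $f_-$ is the sum of the partial fractions at the roots of unity in $q$. We say that $f$ \emph{lies on the cone} if $f_-$ equals the sum in \eqref{J} with the input $\t$. Here the Novikov monomials may contain powers of $y$, and the twisting may contain inverse Euler classes of bundles of weight $\pm1$ in $y$.

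\begin{Lemma}\label{rat}
The following are equivalent: $f$ lies on the cone; its expansion at $y=0$ lies on the cone; its expansion at $y=\infty$ lies on the cone.
\end{Lemma}

\begin{proof}
Modulo $R^{(n)}$ the sum in \eqref{J} is finite, so the condition is an identity over the $\lambda$-ring $\QQ[y^{\pm1},(1-y^k)^{-1}\colon k>0]$. Both expansions are injective homomorphisms of $\lambda$-rings, and they send $\t$ to $\K_+$ and $f_-$ to $\K_-$.
\end{proof}

\section{The wall-crossing theorem}\label{S3}

Let $T=\CC^\times$, with standard character $\Lambda$. An \emph{elementary cobordism} is a connected smooth projective $T$-variety $W$ with the following two properties.
\begin{itemize}
\item The fixed components are $X_+$, $Z$ and $X_-$, where $X_-$ may be empty. The components $X_\pm$ are divisors with normal weights $\mp1$. The normal bundle of $Z$ is $N_+\oplus N_-$, where $N_\pm$ has weight $\pm1$ and rank $r_\pm$.
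\item Let $a$ and $b$ be the classes of orbit closures joining $Z$ to $X_+$ and to $X_-$, with $b=0$ if $X_-=\varnothing$. There is a $T$-invariant morphism $\pi$ from $W$ to a projective variety such that every curve contracted by $\pi$ has class in $\ZZ_{\ge0}a+\ZZ_{\ge0}b$.
\end{itemize}
There are three basic examples.
\begin{enumerate}
\item The blowup of $X\times\PP^1$ along $Z\times0$. Here $X_+=\widetilde X$, $X_-=X$, $N_+=N\Lambda$, $N_-=\Lambda^{-1}$, and $\pi$ maps to $X$.
\item The bundle $\PP(V\oplus\O)$ over $Z$. Here $X_+=\PP(V)$, $X_-=\varnothing$, $N_+=V\Lambda$ and $N_-=0$.
\item Thaddeus' master space \cite{Th} for two adjacent free GIT quotients $X_\pm$ of a projective $T$-manifold, when the wall carries one fixed component $Z$, with normal weights $\pm1$. Here $\pi$ maps to the quotient on the wall. The map $X_+\dashrightarrow X_-$ is the standard flip replacing $\PP(N_+)$ by $\PP(N_-)$, and it is a flop when $r_+=r_-$.
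\end{enumerate}
The Kirwan maps $\kappa_\pm\colon K_T(W)\to K(X_\pm)$ restrict a class to $X_\pm$ and set the equivariant normal line bundle equal to $1$.

\emph{Levels.} Fix an equivariant algebraic virtual bundle $E$ on $W$ whose restrictions $E_\pm$ to $X_\pm$ have weight zero. For an equivariant virtual bundle $V$ on a fixed component, with Chern roots $\nu$ of weights $w$, put
\[
\delta(V)=\prod_\nu(-\nu)^{-w}q^{-w(w-1)/2}.
\]
Let $\ell=\sum w^2$ be the signed sum over the roots of $E|_Z$. To the two ends $p=0,\infty$ of the torus we attach a local coordinate, a level and an integer:
\begin{align*}
u_0&=\Lambda, & E_0&=E|_Z+N_+, & n_0&=-\ell-r_+,\\
u_\infty&=\Lambda^{-1}, & E_\infty&=E|_Z+N_-, & n_\infty&=\ell+r_- .
\end{align*}
Then $\delta(E_p)=\pm q^cu_p^{n_p}P_p$ for an integer $c$ and a line bundle $P_p$ on $Z$.

\emph{Ground rings.} We have $[X_+]\cdot a=1$ and $[X_-]\cdot a=[X_+]\cdot b=0$, and $[X_-]\cdot b=1$ if $b\ne0$. Hence $[X_+]+[X_-]$ is $\pi$-ample. Choose the pullback $H$ of an ample class so positive that $\omega=H+[X_+]+[X_-]$ is ample, and that $\omega\cdot d\ge2$ for every effective $d$ with $H\cdot d>0$.

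Choose finitely many generators $\phi_\alpha$ of the $\ZZ[\Lambda^{\pm1}]$-module $K_T(W)$ whose Kirwan images span $K(X_\pm)$. Put $t=\sum\tau_\alpha\phi_\alpha$, where the $\tau_\alpha$ are free $\lambda$-ring generators. Give $\lambda^k\tau_\alpha$ degree $k$, and $Q^d$ degree $\omega\cdot d$. From now on $R$ is the completed ring generated by the $\lambda^k\tau_\alpha$ and the $Q^d$ with $d\in H_2(W)$ effective. Let $C=\prod_{n\ge0}C_n$ be the similar ring in which all $d$ with $\omega\cdot d\ge0$ are allowed. With a new line variable $s$ of degree $0$, put
\[
B=\ZZ\big[q^{\pm1},s^{\pm1},(1\pm q^ks)^{-1}\colon k\in\ZZ\big],\qquad A=\prod_nC_n\otimes B,\qquad A_\pm=\prod_nC_n[q^{\pm1}]((s^{\pm1})).
\]
Expansion at $s=0$ embeds $A$ into $A_+$, and expansion at $s=\infty$ embeds it into $A_-$.

\emph{The modules of $X_\pm$.} Put $x_+=Q^as^{-1}$ and $x_-=Q^bs$. We take the theory of $X_\pm$ over $C((s^{\pm1}))$, with the Novikov monomials $Q^dx_\pm^{-[X_\pm]\cdot d}$. A line in a fibre of $\PP(N_\pm)\subset X_\pm$ gets the monomial $s^{\pm1}$.

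\emph{The modules of $Z$.} We take the theory of $Z$ of level $E_p$ over $C((u_p))$. The weights of $E_p$ only have the effect of replacing $Q^d$ by $Q^d\Lambda^{-c_1(P_p)\cdot d}$. Let $\sigma$ be the substitution $\Lambda\mapsto q\Lambda$. By Proposition \ref{giv}(b), applied to the grading by powers of $\Lambda$, the operator
\begin{equation}\label{sZ}
s:=\delta(E_p)\,\sigma
\end{equation}
acts on $M_Z^{E_p}(t')$ for every small $t'$. It shifts the order in $u_p$ by $n_p$. If $\pm n_p>0$, this makes $M_Z^{E_p}(t')$ a free $A_\pm$-module of rank $|n_p|\rk K(Z)$. A basis consists of the $u_p^jU_{t'}\phi$, where $0\le j<|n_p|$ and $\phi$ runs over a basis of $K(Z)$. We denote this module by $M_Z^{E_p}(t')\langle|n_p|\rangle$.

\emph{Operators.} For an equivariant line bundle $L$ on $W$, of weight $w$ on $Z$, put $\deg_LQ^d=-c_1(L)\cdot d$, $\deg_Ls=-w$ and $\deg_L\tau_\alpha=\deg_L\Lambda=0$. The difference operator $\A_L$ acts as $\kappa_\pm(L)q^{\deg_L}$ on the modules of $X_\pm$, as $L|_Z\,q^{\deg_L}$ on those of $Z$, and as $Lq^{\deg_L}$ on the loop space of $W$. We also put $\nabla_\alpha=(1-q)\p_\alpha$, where the derivation $\p_\alpha=\p/\p\tau_\alpha$ kills $\Psi^k\tau_\beta$ for $k>1$.

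\begin{Theorem}\label{main}
There exist a free $A$-module $\G$ of finite rank with operators $\A_L$ and $\nabla_\alpha$, small parameters
\[
t_\pm\in K(X_\pm)\otimes C((s^{\pm1})),\qquad t_p\in K(Z)\otimes C((u_p)),
\]
and isomorphisms of $A_\pm$-modules
\[
\G\otimes_AA_\pm\ \cong\ M_{X_\pm}^{E_\pm}(t_\pm)\ \oplus\bigoplus_{p\colon\pm n_p>0}M_Z^{E_p}(t_p)\langle|n_p|\rangle
\]
which commute with all $\A_L$ and $\nabla_\alpha$. The coefficient of $Q^0s^0$ in $t_\pm$ is $\kappa_\pm(t)$. If $n_0n_\infty\ne0$, then $B$ can be replaced by $\ZZ[q^{\pm1},s^{\pm1}]$.
\end{Theorem}

The parameters $t_\pm$ play the role of mirror maps. They are versal (Remark \ref{versal}), so the theorem concerns the whole genus-0 theory of $X_\pm$. In the corollaries we omit the parameters and use the sign $\approx$ as in the Introduction. The line bundle $\mathsf L=\Lambda\otimes\O(X_+-X_-)$ has weight $0$ on $X_\pm$ and restricts to $\Lambda$ on $Z$, so the level $E=\ell\,\mathsf L$ realizes any integer $\ell$.

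\begin{Corollary}[blowups]\label{blow}
Let $\widetilde X$ be the blowup of a projective manifold $X$ along a connected submanifold $Z$ of codimension $r\ge2$, with normal bundle $N$ and exceptional divisor $D$. Then
\[
M_{\widetilde X}\oplus M_Z\langle1\rangle\approx M_X\oplus M_Z^N\langle r\rangle,\qquad
M_{\widetilde X}^{-\O(-D)}\approx M_X\oplus M_Z^N\langle r-1\rangle .
\]
\end{Corollary}

\begin{Corollary}[projective bundles]\label{proj}
For any vector bundle $V$ of rank $r$ on a projective manifold $Z$, we have $M_{\PP(V)}\approx M_Z^V\langle r\rangle$.
\end{Corollary}

\begin{Corollary}[flips and flops]\label{flip}
Let $r_+\ge r_-$ and $E=-r_-\mathsf L$. Then
\[
M_{X_+}^{E_+}\approx M_{X_-}^{E_-}\oplus M_Z^{N_+}\langle r_+-r_-\rangle ,
\]
where the last summand is absent for a flop.
\end{Corollary}

\begin{proof}[Proof of the corollaries]
Take $E=0$ and $E=-\mathsf L$ in example (1), and $E=0$ in example (2). The pairs $(n_0,n_\infty)$ are $(-r,1)$, $(1-r,0)$ and $(-r,0)$. In Corollary \ref{flip} the pair is $(r_--r_+,0)$. Trivial bundles do not contribute to the level, since $\u\O=0$.
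\end{proof}

\begin{Remark}
The operator $\A_\Lambda$ satisfies $\A_\Lambda s=q^{-1}s\A_\Lambda$. It is regular singular on the module of $X_\pm$, while on the modules of $Z$ it has the size of $s^{\pm1/n_p}$. Thus Theorem \ref{main} describes the decompositions of $\G$ by slopes \cite{Sa} at $s=0$ and $s=\infty$.
\end{Remark}

\section{Fixed point localization and shift operators}\label{S4}

Let $i_\pm\colon X_\pm\to W$ be the inclusions. We use the following standard facts (cf.\ \cite{HaL}).

\begin{Lemma}\label{BB}
The Poincar\'e pairing on $K_T(W)$ is perfect over $\ZZ[\Lambda^{\pm1}]$. Restriction to $W^T$ is injective, and restriction to $X_\pm$ is surjective. The classes vanishing on $X_\mp$ restrict to $Z$ onto the ideal $\Eu(N_\mp)K_T(Z)$. Those vanishing on both $X_\mp$ and $Z$ form $i_{\pm*}K_T(X_\pm)$.
\end{Lemma}

\begin{proof}
Each of the two Bia{\l}ynicki-Birula stratifications filters $K_T(W)$ with quotients $K_T(F)$, where $F$ runs over the fixed components, because the Euler classes of the strata are not zero divisors. The closures of the strata in $W\times F$ split these filtrations, so they remain exact modulo torsion. The pairing between the two opposite filtrations is triangular, and its diagonal blocks are the Poincar\'e pairings of the $F$.
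\end{proof}

For $\gamma\in K_T(Z)$, let $j_\pm(\gamma)$ be a class which vanishes on $X_\mp$ and restricts to $\gamma\Eu(N_\mp)$ on $Z$. It is well defined in
\[
K^\circ=K_T(W)\big/\big(i_{+*}K_T(X_+)+i_{-*}K_T(X_-)\big).
\]
Restriction to $Z$ descends to $K^\circ$, and the lemma gives exact sequences
\begin{equation}\label{exact}
0\to K_T(Z)\xrightarrow{\ j_\mp\ }K^\circ\xrightarrow{\ \kappa_\pm\ }K(X_\pm)\to0 .
\end{equation}

Let $\J_W$ be the value at $t$ of the equivariant J-function of $W$ of level $E$ over $R$, and let $M_W=U_t\K_+$. The module $M_W$ is topologically generated over $R[q^{\pm1},\Lambda^{\pm1}]$ by the vectors $U_t\phi_\alpha=\p_\alpha\J_W$. The next statement adapts the localization argument of J.~Brown \cite{Br}; see also \cite{FL,G2,IK}.

\begin{Proposition}\label{loc}
Let $F$ be a fixed component, with normal bundle $N_F$.
\begin{enumerate}
\item[(i)] Each coefficient of $\J_W|_F$ is an element of $K(F)[q^{\pm1},\Lambda^{\pm1}]$ divided by a product of factors $1-q^k$ and $1-q^m\Lambda^{\pm1}$, with $k,m>0$.
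\item[(ii)] In the sense of Lemma \ref{rat}, $\J_W|_F$ lies on the cone of $F$ twisted by $\Det(\u{E|_F})/\Eu(\u{N_F})$.
\item[(iii)] Let $F=X_+$ and $\mu=N_F^\vee$. In the coefficient of $Q^\beta$, the denominators involving $\Lambda$ can be taken to be distinct factors $1-q^m\mu$, with $m>0$ and $\beta-ma$ effective.
\end{enumerate}
\end{Proposition}

\begin{proof}
Apply virtual localization \cite{Qu} to \eqref{J}. Call a fixed stable map with $\ev_0\in F$ a \emph{leg} if the marking $0$ lies on a component which covers a one-dimensional orbit, say with degree $m$. Let $\mathbf l(q)$ be the total contribution of the legs. On a locus of legs, $L_0^m$ is the cotangent line of the orbit closure, which has weight $\pm1$. So $\mathbf l$ has poles only where $q^m\Lambda^{\pm1}=1$.

Any other fixed map with $\ev_0\in F$ consists of a maximal connected subcurve $\Sigma$ which contains the marking $0$ and is mapped into $F$, together with legs attached to $\Sigma$ at their markings $0$. With these nodes marked, $\Sigma$ is a stable map to $F$. The fixed locus and its virtual structure sheaf are obtained from those of $\Sigma$ and of the legs by fibre products over $F$.

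By the normalization sequence, $\u E$ and $\u{TW}$ are sums of the corresponding classes of $\Sigma$ and of the legs. So $\Sigma$ contributes the factor $\Det(\u{E|_F})/\Eu(\u{N_F})$. Smoothing the node at the $i$th special point of $\Sigma$ contributes $1/(1-L_iL_0')$, where $L_0'$ is the cotangent line of the leg. The sum over all legs at this point is therefore the insertion $\mathbf l(L_i)$. The legs and the original markings on $\Sigma$ are unordered, so we take invariants under their permutations. The result is the sum in \eqref{J} for the twisted theory of $F$, with the input $t|_F+\mathbf l$. It has poles only at roots of unity.

Multiply a coefficient of $\J_W|_F$ by the denominators just found. The product is a polynomial in $q$. By \eqref{J} it is also a power series in $q$ over $K(F)[\Lambda^{\pm1}]$. This proves (i) and (ii).

If $F=X_+$, then $L_0^m=\ev_0^*\mu$ on a locus of legs, so the denominator of its contribution is $1-q^m\mu$. The orbit has class $a$ or $a+b$, so $\beta-ma$ is effective. This gives (iii).
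\end{proof}

Define the \emph{shift operator} $\S$ by its restrictions to the fixed components:
\begin{equation}\label{shift}
\begin{gathered}
(\S f)|_{X_+}=\frac{Q^a}{\Eu(q^{-1}N_{X_+})}\,\sigma f|_{X_+},\qquad
(\S f)|_{X_-}=Q^{-b}\Eu(N_{X_-})\,\sigma f|_{X_-},\\
(\S f)|_Z=\Delta\,\sigma f|_Z,\qquad \Delta=\delta(E|_Z)\frac{\Eu(N_+)}{\Eu(q^{-1}N_-)} .
\end{gathered}
\end{equation}
Put $\hat x_+=Q^a\S^{-1}$ and $\hat x_-=Q^b\S$. The construction below is the usual one \cite{BMO,I1,Ok}, carried out with permutable inputs and a level. K-theoretic shift operators are also considered in \cite{QKS}, in connection with quantum Kirwan maps.

\begin{Proposition}\label{seidel}
The operators $\hat x_\pm$, $\A_L$ and $\nabla_\alpha$ preserve $M_W$.
\end{Proposition}

\begin{proof}
For $k\in\{0,\pm1\}$, let $\widehat W\to\PP^1$ be the $W$-bundle associated with the $k$th power of the cocharacter of $T$. It carries an action of $T\times\CC^\times$, where the character $q$ of the second factor is the cotangent line at $\infty\in\PP^1$. The torus acts on the fibre $W_0$ through $\Lambda$, and on the fibre $W_\infty$ through $q^k\Lambda$. Every class $V\in K_T(W)$ extends to a class $\widehat V$ on $\widehat W$, which restricts to $V$ and to $\sigma^kV$ on these fibres.

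Consider genus-0 stable maps to $\widehat W$ of degree $1$ over $\PP^1$, and twist by $\Det(\ft_*\ev^*\widehat E)$. At two markings insert the push-forwards of $\phi$ from $W_0$ and of $\sigma^k\psi$ from $W_\infty$. At any number of permutable markings insert $\widehat t$. Sum over the degrees, measured from the minimal fixed section. The moduli spaces are proper, so the result $b_k(\phi,\psi)$ is a Laurent polynomial in $q,\Lambda$ over $R$.

Now localize. A fixed map consists of the section through a point of a fixed component $F$, with trees attached in $W_0$ and $W_\infty$. The Euler classes produced by the two push-forwards cancel those of the motions of the two attaching points along $\PP^1$. Smoothing the nodes gives $1/(1-q^{-1}L)$ at $0$ and $1/(1-qL)$ at $\infty$. So the trees, including the trivial ones, sum up to $U_t(q^{-1})\phi|_F$ and $\sigma^k(U_t(q)\psi)|_F$.

A Chern root $\nu$ of weight $w$ has Euler characteristic
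\[
\frac{\nu}{1-q^{-1}}+\frac{q^{kw}\nu}{1-q}=\nu-\nu\,\frac{1-q^{kw}}{1-q}
\]
on the section. Apply $1/\Eu$ to this for the roots of $N_F$, and $\Det$ for the roots of $E|_F$. The first summands give the localization of the pairing $(\phi,\psi)=\chi_T(W;\phi\psi\Det E)$. The second summands give the multipliers of $\S^k$ in \eqref{shift}. For $k=1$, the sections through $Z$ and $X_+$ exceed the minimal one by $b$ and $a+b$, and the case $k=-1$ is symmetric. Thus
\begin{equation}\label{pair}
b_k(\phi,\psi)=\big(U_t(q^{-1})\phi,\ \mathsf D\,U_t(q)\psi\big),
\end{equation}
with $\mathsf D=\hat x_-,1,\hat x_+$ for $k=1,0,-1$ respectively.

For $k=0$ we make two modifications, using that $\O_{W_\infty}$ restricts to $0$ on $W_0$ and to $1-q$ on $W_\infty$. First, add $(L-1)\otimes\O_{W_\infty}$ to $\widehat E$. The section acquires the factor $L$, and a tree of degree $d$ at $\infty$ acquires $\Det((1-q)\u L)=q^{-c_1(L)\cdot d}$. This gives \eqref{pair} with $\mathsf D=\A_L$. Second, add $\epsilon\phi_\alpha\otimes\O_{W_\infty}$ to $\widehat t$. The coefficient of $\epsilon$ is \eqref{pair} with $\mathsf D=\nabla_\alpha$.

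In all cases the right side of \eqref{pair} is a Laurent polynomial. The form $b_0$ is perfect, since it is so modulo $R_+$. Hence there is $\psi'\in\K_+$ such that this right side equals $b_0(\phi,\psi')$ for all $\phi$. Then $\mathsf DU_t\psi=U_t\psi'$.
\end{proof}

\section{Fixed divisors and Jackson sums}\label{S5}

We treat $X_+$ and write $x=x_+$. The case of $X_-$ follows by reversing the action, which inverts $\Lambda$, $s$ and $\S$.

Write $\mu=P\Lambda$, where $P$ is the non-equivariant conormal bundle of $X_+$. Let $\mathcal V$ be the space of $K(X_+)$-valued Laurent polynomials in $\mu$ and $q$, divided by some $(q\mu;q)_m$ with $m\ge0$ and by factors $1-q^k$. By Proposition \ref{loc}(iii), the coefficients of the restrictions of $\J_W$ and of the elements of $M_W$ lie in $\mathcal V$. The operator $\hat x_+$ acts on restrictions by the automorphism $\xi$ of $\mathcal V$ given by
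\[
\xi f=(1-\mu)f(\mu/q),\qquad \xi^{-k}f=f(q^k\mu)/(q\mu;q)_k\quad(k\in\ZZ).
\]
Define the Jackson sum
\[
I(f)=\sum_{k\in\ZZ}x^k\,(\xi^{-k}f)\big|_{\mu=1},
\]
and put $\Phi_+(f)=I(f|_{X_+})$, coefficient by coefficient. For $m>0$, the term $x^{-m}$ vanishes unless $f$ has a pole at $q^m\mu=1$. Directly from the definition and from $\eq(x)=\sum_{k\ge0}x^k/(q;q)_k$,
\begin{equation}\label{Irules}
I(\xi f)=xI(f),\qquad I(\mu f)=q^{x\p_x}I(f),\qquad I(\mu^j)=\eq(x)\,(x;q)_j .
\end{equation}

\begin{Lemma}\label{atinfty}
The series $G(f)=I(f)/\eq(x)$ is a rational function of $x$. If $f=\sum_jf_j\mu^j$ is the expansion at $\mu=\infty$, then the expansion of $G(f)$ at $x=\infty$ is $\sum_jf_j\,(x;q)_j$.
\end{Lemma}

\begin{proof}
Every $f\in\mathcal V$ is obtained by applying some $\xi^{-m}$ to a Laurent polynomial in $\mu$, so the first claim follows from \eqref{Irules}. The series $\sum f_j(x;q)_j$ converges, because $(x;q)_j$ has order $x^j$ at infinity. It agrees with $G$ on Laurent polynomials. It also transforms $\xi$ into $x$, because $(x;q)_j-(x;q)_{j+1}=q^jx\,(x;q)_j$.
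\end{proof}

Let $R_{X_+}\subset C((s))$ be the closed subring generated by $R$, $x$, $s$ and the Novikov monomials of $X_+$. Grade it by twice the degree plus the exponent of $s$. Both $x$ and $s$ get degree $1$, and the monomial of a curve class $d$ in $X_+$ gets degree $2H\cdot d+[X_+]\cdot d\ge\omega\cdot d$. Hence $R_{X_+}$ is a ground ring. It is also a subring of $R((x))$, by $s=Q^a/x$.

By Proposition \ref{loc}(iii), a term $Q^\beta x^{-m}=Q^{\beta-ma}s^m$ with $m>0$ occurs in $\Phi_+(f)$ only if $\beta-ma$ is effective. So $\Phi_+(\J_W)$ and $\Phi_+(M_W)$ are defined over $R_{X_+}$.

\begin{Proposition}\label{divisor}
The series $\Phi_+(\J_W)$ lies on $\L_{X_+}^{E_+}$. Let $t_+$ be its parameter in the sense of Proposition \ref{giv}(a). Then $\Phi_+$ maps $M_W$ into $M_{X_+}^{E_+}(t_+)$, transforms $\S$ into multiplication by $s$, and commutes with $\A_L$ and $\nabla_\alpha$. Modulo the ideal $(R_{X_+})_+$, it sends $U_t\phi$ to $\kappa_+(\phi)$. The coefficient of $Q^0s^0$ in $t_+$ is $\kappa_+(t)$.
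\end{Proposition}

\begin{proof}
Write $\J_W|_{X_+}=f=\sum_\beta f_\beta Q^\beta$ and $n(\beta)=[X_+]\cdot\beta$. The grading $n$ and the line bundle $P$ satisfy the assumption of Proposition \ref{giv}(b). Put $\A=Pq^n$. In Steps 1 and 2, $\L$ is the cone of $X_+$ of level $E_+$ with the Novikov monomials $Q^d$.

\emph{Step 1.} Expand at $\Lambda=0$. Propositions \ref{loc}(ii) and \ref{giv}(c) give $\eq(q\mu)^{-1}f\in\L$. Applying $\eq(q\Lambda\A)$, we find that
\[
h=\sum_\beta h_\beta Q^\beta,\qquad h_\beta=(q\mu;q)_{n(\beta)}\,f_\beta ,
\]
lies on $\L$. It is rational in $\Lambda$. By Lemma \ref{rat}, its expansion $\sum h_{\beta,j}Q^\beta\Lambda^j$ at $\Lambda=\infty$ lies on $\L$ too. We work over a ground ring $R'\subset R((\Lambda^{-1}))$ as in Section \ref{S2} which contains this expansion, and denote by $j$ its grading by powers of $\Lambda$.

\emph{Step 2.} Apply Proposition \ref{giv}(b) to the pairs $(P,n-j)$, $(P,n)$, $(\O,-j)$ and $(\O,0)$. It shows that the operator
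\[
\frac{\eq(qyPq^{n-j})\ \eq(qy)}{\eq(qyPq^n)\ \eq(qyq^{-j})}=\frac{(qyPq^n;q)_{-j}}{(qy;q)_{-j}}
\]
preserves $\L$ over $R'[[y]]$. On each monomial it acts by a rational function of $y$ which tends to $(Pq^n)^{-j}$ as $y\to\infty$. Use Lemma \ref{rat} and put $y^{-1}=0$. We get
\[
\sum g_{\beta,j}Q^\beta\Lambda^j\in\L,\qquad g_{\beta,j}=h_{\beta,j}\,P^{-j}q^{-jn(\beta)} .
\]

\emph{Step 3.} Apply the operator $\eq(xq^j)/\eq(x)=(x;q)_j$, and then the substitution $\Lambda\mapsto\Lambda/x$. The resulting point $\sum g_{\beta,j}Q^\beta\Lambda^jx^{-j}(x;q)_j$ of $\L$ is rational in $x$ and regular at $x=\infty$. By Lemma \ref{rat} it lies on $\L$ over $R'[[x^{-1}]]$. Next apply the homomorphism of $\lambda$-rings
\[
R'[[x^{-1}]]\to R((x^{-1})),\qquad \Lambda\mapsto x,\quad Q^\beta\mapsto Q^\beta x^{-n(\beta)}.
\]
It produces the Novikov monomials of Section \ref{S3} and the point
\begin{equation}\label{Gpoint}
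\sum_\beta Q^\beta x^{-n(\beta)}\sum_jg_{\beta,j}\,(x;q)_j\ \in\ \L_{X_+}^{E_+}.
\end{equation}

\emph{Step 4.} As functions of $\mu$, we have $\sum_jg_{\beta,j}\mu^j=h_\beta(q^{-n(\beta)}\mu)=\xi^{n(\beta)}f_\beta$. By Lemma \ref{atinfty}, the series \eqref{Gpoint} is therefore the expansion of $G(f)$ at $x=\infty$. Since $G(f)\equiv1-q\bmod R_+$, Lemma \ref{rat} shows that its expansion at $x=0$ lies on the cone over $R((x))$. So does $\Phi_+(\J_W)=\eq(x)G(f)$, by Proposition \ref{giv}(b). Equation \eqref{J} then holds over the subring $R_{X_+}$. This proves the first assertion.

The map $r\mapsto r+\epsilon\p_\alpha r$ is a homomorphism of $\lambda$-rings. Hence $\Phi_+(U_t\phi_\alpha)=\p_\alpha\Phi_+(\J_W)$ is a tangent vector, and lies in $M_{X_+}^{E_+}(t_+)$. The statement on $\S$ is the first rule in \eqref{Irules}, and that on $\nabla_\alpha$ is clear.

Let $L$ have weights $w$ on $Z$ and $w_+$ on $X_+$. Then $c_1(L)\cdot a=w-w_+$, so $\deg_Lx=w_+$. Also $L|_{X_+}=\kappa_+(L)\mu^{w_+}$. The second rule in \eqref{Irules} now shows that $\Phi_+$ commutes with $\A_L$. In particular it transforms $\Lambda^{\pm1}$ into operators preserving $M_{X_+}^{E_+}(t_+)$, so it maps all of $M_W$ into this module.

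Finally, the coefficient of $Q^0x^0$ in $\Phi_+(f)$ is $\kappa_+(f|_{Q=0})$. The contribution of constant maps to \eqref{J} commutes with the $\lambda$-homomorphism $\kappa_+$. This gives the last two assertions.
\end{proof}

\begin{Remark}\label{versal}
The difference $t_+-\sum\tau_\alpha\kappa_+(\phi_\alpha)$ lies in the ideal generated by the non-trivial monomials $Q^\beta s^k$ of $R_{X_+}$, and the $\kappa_+(\phi_\alpha)$ span $K(X_+)$. By successive approximation, every parameter over a ground ring containing these monomials is obtained from $t_+$ by a substitution of the $\tau_\alpha$. This includes the parameter $0$, which gives the ordinary small quantum K-theory.
\end{Remark}

\section{The centre and level structures}\label{S6}

For $p=0,\infty$, let $\Phi_p(f)$ be the expansion of $f|_Z$ at $\Lambda=p$ multiplied by $\Box_p$, where
\[
\Box_0=\frac{\eq(N_+)}{\eq(qN_-^\vee)},\qquad \Box_\infty=\frac{\eq(N_-)}{\eq(qN_+^\vee)} .
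\]
Each $\Box_p$ is a power series in $u_p$ with constant term $1$. Let $\m\subset C$ be the ideal of elements of positive degree.

\begin{Proposition}\label{centre}
The series $\Phi_p(\J_W)$ lies on $\L_Z^{E_p}$. Let $t_p$ be its parameter. Then $\Phi_p$ maps $M_W$ into $M_Z^{E_p}(t_p)$, transforms $\S$ into the operator \eqref{sZ}, and commutes with $\A_L$ and $\nabla_\alpha$. Modulo $\m$,
\begin{equation}\label{Zlead}
M_Z^{E_p}(t_p)\equiv\Box_p\cdot K(Z)\otimes C_0[q^{\pm1}]((u_p)),\qquad \Phi_p(U_t\phi)\equiv\Box_p\,\phi|_Z .
\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{elem}, the twisting class of Proposition \ref{loc}(ii) can be written in two ways:
\[
\frac{\Det\u{E|_Z}}{\Eu(\u{N_+})\Eu(\u{N_-})}=\frac{\Det\u{E_0}}{\Eu(\u{N_+}^\vee)\Eu(\u{N_-})}=\frac{\Det\u{E_\infty}}{\Eu(\u{N_-}^\vee)\Eu(\u{N_+})} .
\]
The middle expression has the form required by Proposition \ref{giv}(c) at $\Lambda=0$, and the last one has it at $\Lambda=\infty$. This proves the first assertion. Differentiating in $\tau_\alpha$, we get $\Phi_p(M_W)\subset M_Z^{E_p}(t_p)$.

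Since $\sigma N_\pm=q^{\pm1}N_\pm$, formula \eqref{elem} gives
\[
\frac{\Box_0}{\sigma\Box_0}=\frac{\Eu(q^{-1}N_-)}{\Eu(N_+^\vee)},\qquad
\frac{\Box_\infty}{\sigma\Box_\infty}=\frac{\Eu(qN_-^\vee)}{\Eu(N_+)} .
\]
We also have $\Eu(N_+)/\Eu(N_+^\vee)=\delta(N_+)$ and $\Eu(qN_-^\vee)/\Eu(q^{-1}N_-)=\delta(N_-)$. Therefore $\Box_p\Delta=\delta(E_p)\,\sigma\Box_p$, which is the statement on $\S$. Commutation with $\A_L$ and $\nabla_\alpha$ is clear.

Modulo $\m$ only constant maps contribute, and $U_{t_p}$ is multiplication by $\eq(t_p)$ (see \cite{G3} or \cite[Section 3]{GY}). Also $\Phi_p(\J_W)\equiv(1-q)\Box_p$. By Proposition \ref{giv}(a), $\Box_p$ and $\eq(t_p)$ differ by a unit of $\K_+$. This gives \eqref{Zlead}.
\end{proof}

\section{Proof of the wall-crossing theorem}\label{S7}

Let $\P=\prod_nK_T(W)\otimes C_n\otimes B$. We identify it, through $U_t$, with the completed extension of scalars of $M_W$ to $A$, and write $\m\P$ for its part of positive degree. The maps of Sections \ref{S5} and \ref{S6} do not lower the degree. They extend to $A$-linear maps
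\[
\Theta_\pm=\Phi_\pm\oplus\bigoplus_{\pm n_p>0}\Phi_p
\]
from $\P$ to the right sides in Theorem \ref{main}. Put
\[
\N=\ker\Theta_+\cap\ker\Theta_-,\qquad \G=\P/\N .
\]
By Proposition \ref{seidel}, the operators $\A_L$ and $\nabla_\alpha$ act on $\P$. They commute with $\Theta_\pm$, and so they act on $\G$.

\begin{Lemma}\label{rel}
Modulo $\N+\m\P$, the classes in $i_{\pm*}K_T(X_\pm)$ vanish, and so does
\[
\rho(\gamma)=s\,j_+(\gamma)-j_-\big(\delta(E|_Z)\,\sigma\gamma\big)
\]
for every $\gamma\in K_T(Z)$.
\end{Lemma}

\begin{proof}
For $v\in M_W$, the difference $\hat x_\pm v-x_\pm v$ lies in $\N$, by Propositions \ref{divisor} and \ref{centre}. If $X_\pm\ne\varnothing$, the scalar $x_\pm$ has degree $1$, while \eqref{shift} gives $\hat x_\pm U_t\phi\equiv i_{\pm*}(\sigma^{\mp1}\phi|_{X_\pm})$ modulo $R_+$. Restriction to $X_\pm$ is surjective, so the first claim follows.

Now take $v=U_tj_+(\gamma)$. By Proposition \ref{seidel} we can write $\hat x_-v=U_t\sum_dQ^d\psi_d$, with $d$ effective.

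Suppose $X_-\ne\varnothing$. We claim that $\psi_d=0$ for $d\in\ZZ_{\ge0}a$. These classes form a face of the effective monoid, cut out by $H$ and then by $[X_-]$. So we may set all other $Q^d$ to zero. Then $\hat x_-v$ vanishes on $Z$ and on $X_+$, because of the factor $Q^b$. An irreducible curve of class $ia$ cannot meet $X_-$: it would lie in $X_-$, since $[X_-]\cdot a=0$, and yet meet $X_+$. So only constant maps contribute to $v|_{X_-}$, and it vanishes together with $j_+(\gamma)|_{X_-}$. This proves the claim.

By the choice of $\omega$, every remaining $d$ satisfies $\omega\cdot(d-b)\ge0$, with equality only for $d=b$. The same is trivially true when $X_-=\varnothing$. Hence $Q^{-b}\hat x_-v$ is an element of $\P$. It is congruent to $sv$ modulo $\N$, because the targets of $\Theta_\pm$ have no $Q^b$-torsion.

Modulo $\m\P$ this element is the coefficient of $Q^b$ in $\hat x_-v$ at $\tau=0$. By \eqref{shift}, that coefficient vanishes on $X_+$, and its restriction to $Z$ is
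\[
\Delta\,\sigma\big(\gamma\Eu(N_-)\big)=\delta(E|_Z)\,\sigma(\gamma)\,\Eu(N_+).
\]
So it represents $j_-(\delta(E|_Z)\sigma\gamma)$.
\end{proof}

The generators in the next lemma are a K-theoretic form of the windows of \cite{HL}. Since $n_0+n_\infty=r_--r_+$, we can put
\[
m=r_++\sum_{n_p>0}n_p=r_-+\sum_{n_p<0}|n_p| .
\]
Let $K^\circ_m\subset K^\circ$ be the group of classes whose restriction to $Z$ involves only $\Lambda^0,\dots,\Lambda^{m-1}$.

\begin{Lemma}\label{window}
The group $K^\circ_m$ is free of rank $\rk K(X_\pm)+(m-r_\pm)\rk K(Z)$, for either sign. Lifts of its basis to $K_T(W)$ generate the $A$-module $\G$.
\end{Lemma}

\begin{proof}
The Laurent polynomial $\Eu(N_+)$ has exponents in $[-r_+,0]$, and $\Eu(N_-)$ has exponents in $[0,r_-]$. Their extreme coefficients are units. By \eqref{exact} and division with remainder by $\Eu(N_\pm)$, the map $\kappa_\pm\colon K^\circ_m\to K(X_\pm)$ is onto. Its kernel consists of the $j_\mp(\gamma)$ with $\gamma$ supported on a fixed set of $m-r_\pm$ consecutive powers of $\Lambda$. This gives the rank.

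For $\gamma\in K(Z)$ we have
\[
\rho(\gamma\Lambda^k)|_Z=\gamma\Lambda^k\big(s\Eu(N_-)-q^k\delta(E|_Z)\Eu(N_+)\big).
\]
The two terms in brackets have exponents in $[0,r_-]$ and in $[-\ell-r_+,-\ell]$. The convex hull of these intervals has length $m$. Each extreme coefficient has one of the forms $s\eta$, $q^c\eta'$ or $s\eta+q^c\eta'$, where $\eta$ and $\eta'$ are line bundles up to sign. The last form occurs only if $n_0n_\infty=0$. Line bundles are unipotent in $K(Z)$, so all these coefficients are units of $K(Z)\otimes B$. This is the only point of the proof of Theorem \ref{main} where $1\pm q^ks$ has to be inverted.

Division with remainder now shows that $K^\circ\otimes B$ is spanned by $K^\circ_m$ and the $\rho(\gamma)$. By Lemma \ref{rel}, the lifts generate $\P$ modulo $\N+\m\P$. Since $\N$ is closed, induction on the degree shows that they generate $\P$ modulo $\N$.
\end{proof}

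\begin{Lemma}\label{onto}
The image of $\Theta_\pm$ generates its target over $A_\pm$.
\end{Lemma}

\begin{proof}
We treat $\Theta_+$; the other case is symmetric. By completeness we may work modulo $\m$. Use \eqref{Zlead} to drop the factors $\Box_p$. Then $s$ acts on the summand with index $p$ as $\Delta\sigma$, and $\Delta$ is $u_p^{n_p}$ times an invertible power series. Consider the lattices
\[
\Gamma_+=U_{t_+}K(X_+)\otimes C_0[q^{\pm1}][[s]],\qquad \Gamma_p=K(Z)\otimes C_0[q^{\pm1}][[u_p]]\quad(n_p>0).
\]
Their direct sum $\Gamma$ is free of finite rank over $C_0[q^{\pm1}][[s]]$, and $s\Gamma_p=u_p^{n_p}\Gamma_p$. By Nakayama's lemma, it suffices to approximate every element of $\Gamma$ modulo $s\Gamma$ by an element of the image.

First take an element $(0,(w_p))$, where the $w_p$ are arbitrary Laurent series. The polar parts of a Laurent polynomial at $0$ and at $\infty$ can be prescribed independently. So for every $k$ there is a Laurent polynomial $\gamma$ in $\Lambda$ with
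\[
\gamma-\Eu(N_+)^{-1}s^{-k}w_p\in\Gamma_p
\]
for each relevant $p$. Then $j_-(\gamma)|_Z-s^{-k}w_p$ lies in $\Eu(N_+)\Gamma_p\subset s^{-r_+}\Gamma_p$. By Proposition \ref{divisor}, $\Phi_+$ maps all of $U_tK_T(W)$ into $\Gamma_+$. For $k>r_+$ we conclude that $\Theta_+(s^kj_-(\gamma))\equiv(0,(w_p))$ modulo $s\Gamma$.

It remains to approximate the component in $\Gamma_+$. This is possible because $\Phi_+\equiv\kappa_+$ modulo $s$, and $\kappa_+$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{window}, the number of the chosen generators of $\G$ equals the rank of the free $A_\pm$-module which is the target of $\Theta_\pm$. By Lemma \ref{onto} their images generate this module, and therefore form a basis of it. So the generators are independent over $A$, and $\Theta_\pm$ induces the required isomorphism. The statement on $t_\pm$ is part of Proposition \ref{divisor}.
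\end{proof}

\section{Quantum K-rings}\label{S8}

The quantum K-ring $QK_Y^E(t)=(K(Y)\otimes R,\star_t)$ is identified by $U_t$ with $M_Y^E(t)/(q-1)$. Put $\bar A=A/(q-1)$. In each degree, its elements are rational functions of $s$ with integer coefficients, and with poles only at $0$, $\infty$ and $\pm1$. The following theorem holds for every level $E$, in particular for the untwisted theory.

\begin{Theorem}\label{ring}
The free $\bar A$-module $\R=\G/(q-1)$ is a commutative algebra, and there are ring isomorphisms
\[
\R\otimes_{\bar A}C((s^{\pm1}))\ \cong\ QK_{X_\pm}^{E_\pm}(t_\pm)\times\prod_{p\colon\pm n_p>0}QK_Z^{E_p}(t_p).
\]
If $r_+\ge r_-$, then $\R$ has a direct factor $\R'$ whose expansion at $s=\infty$ is $QK_{X_-}^{E_-}(t_-)$, and whose expansion at $s=0$ is a direct factor of $QK_{X_+}^{E_+}(t_+)$. If $r_+=r_-$, the latter expansion is all of $QK_{X_+}^{E_+}(t_+)$.
\end{Theorem}

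\begin{proof}
Modulo $q-1$, the operators $\nabla_\alpha$ and $\Lambda=\A_\Lambda$ commute and are $\bar A$-linear. Since $\nabla_\alpha U_t1=U_t\phi_\alpha$, they and $\Lambda^{-1}$ generate $\R$ from the vector $U_t1$. This identifies $\R$ with the algebra which they generate.

On each summand in Theorem \ref{main}, $\nabla_\alpha$ reduces to a quantum multiplication, by Proposition \ref{giv}(a). The same holds for every operator $Pq^{\deg}$. Indeed, add $\tau\phi$ to the parameter, with a new variable $\tau$ of degree $0$. The operator commutes with $(1-q)\p_\tau$, and so its reduction commutes with $\phi\,\star$. Thus $\Lambda$ and $s$ act by quantum multiplications as well. The image of $U_t1$ generates the product of the quantum K-rings under these multiplications, and is therefore a unit. Dividing $\Theta_\pm$ by it gives a ring isomorphism.

Let $r_+\ge r_-$, and work in $\R/\m$. The classes $j_+(\gamma\Eu(N_+))$ and $j_-(\gamma\Eu(N_-))$ coincide, since both are represented by the push-forward of $\gamma$ from $Z$. Lemma \ref{rel} shows that
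\[
j_-\big(\gamma\,(s\Eu(N_-)-\delta(E|_Z)\Eu(N_+))\big)=0\qquad\text{for all }\gamma .
\]
Modulo the nilpotent elements of $K(Z)$, the second factor equals $(1-\Lambda)^{r_-}g(\Lambda)$, where
\[
g(\Lambda)=s\pm\Lambda^{n_0}(1-\Lambda)^{r_+-r_-}.
\]
A power of $1-\Lambda$ kills $K(X_+)$, so by \eqref{exact} it maps $K^\circ$ into $j_-K_T(Z)$. It follows that $(1-\Lambda)g(\Lambda)$ is nilpotent in $\R/\m$.

The value $g(1)$ is $s$ or $s\pm1$, which is a unit. Hence $\R/\m$ is the product of a factor on which $1-\Lambda$ is nilpotent and a factor on which $g(\Lambda)$ is nilpotent. Idempotents lift to $\R$. Let $\R'$ be the lift of the first factor.

On the rings of $Z$ the element $1-\Lambda$ is invertible, so they are not part of $\R'$. On the ring of $X_-$ modulo $\m$, the operators $\Lambda^{\pm1}$ preserve the lattice over $C_0[[s^{-1}]]$. So $s^{-1}g(\Lambda)=1+O(s^{-1})$ is invertible there, and this ring belongs to $\R'$ entirely. If $r_+=r_-$, then $g(\Lambda)=\pm\Lambda^{n_0}+s$ is likewise invertible on the ring of $X_+$.
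\end{proof}

\begin{Corollary}\label{last}
Consider the untwisted quantum K-rings, at the versal parameters $t_\pm$ and up to analytic continuation of rational functions of $s$ with integer coefficients.
\begin{enumerate}
\item[(i)] The ring of a projective manifold is a direct factor of the ring of its blowup along any connected smooth centre.
\item[(ii)] For a standard flip as in example (3), with $r_+>r_-$, the ring of $X_-$ is a direct factor of the ring of $X_+$.
\item[(iii)] For a standard flop as in example (3), the rings of $X_+$ and $X_-$ are isomorphic.
\end{enumerate}
In (i) and (ii) the rational functions are Laurent polynomials.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{ring} with $E=0$. In (i) and (ii) we have $n_0n_\infty=-r_+r_-\ne0$ and $g(1)=s$, so no factor $1\pm q^ks$ has to be inverted.
\end{proof}

\end{document}
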